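\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cFp}{\mathcal{F}^{\mathsf{prod}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\kO}{\mathsf{O}}
\newcommand{\kC}{\mathsf{C}}
\newcommand{\kD}{\mathsf{D}}
\newcommand{\kS}{\mathsf{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\cut}{cut}
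\DeclareMathOperator{\dv}{div}

\title{A Dichotomy for Weitz-Style Reductions, and\\ Strong Spatial Mixing on Trees versus Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Weitz's self-avoiding walk tree transfers strong spatial mixing from trees to general graphs for systems with two spins. Liu, Mani and Pernice formulated a randomized multispin version of this reduction and refuted it for a family of interaction matrices containing the ferromagnetic Potts model. Their work left open the antiferromagnetic case, including proper colorings, as well as reductions of any other form.

We prove that a Weitz-style reduction exists if and only if the interaction matrix has at most two distinct rows up to scaling. We then show that the transfer itself can fail. For every $\Delta\ge3$, we construct a spin system with strong spatial mixing on all trees of maximum degree $\Delta$ which, on graphs of maximum degree three, has long-range correlations and a partition function that is NP-hard to approximate. This answers a question of Sly from 2008. Finally, we determine exactly when the image of belief propagation is convex for the antiferromagnetic Potts model.
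\end{abstract}

\section{Introduction}
A \emph{$q$-spin system} assigns one of $q$ spins to each vertex of a graph, and weights each assignment by a product of interactions along the edges. The Ising, hardcore and Potts models are of this form, as is the uniform distribution over proper colorings. The basic algorithmic problems are to sample a configuration, to estimate the partition function, and to estimate the marginal of a vertex. On a tree, belief propagation solves all three, and it also gives a direct way to study decay of correlations. One would therefore like to know that trees are the worst case. The following form of this problem was raised by Sly.

\begin{question}[\cite{Sly08}]\label{q:sly}
Does strong spatial mixing on the $\Delta$-regular tree imply strong spatial mixing on all graphs of maximum degree $\Delta$?
\end{question}

For the hardcore model, Weitz \cite{Wei06} proved that it does. He wrote each marginal of a graph as a marginal of a tree with some pinned vertices. His identity holds for every $2$-spin system, so for such systems strong spatial mixing on all trees of maximum degree $\Delta$ passes to all graphs of maximum degree $\Delta$. An analogue for $q\ge3$ would be valuable. For instance, colorings have strong spatial mixing on trees as soon as $q\ge\Delta+3$ \cite{CLMM23}, far below the range in which it is known on general graphs.

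Liu, Mani and Pernice \cite{LMP24} gave a general definition of a Weitz-style reduction and exhibited matrices that have none. All of their examples have at least two positive eigenvalues. Two possibilities remained: the reduction might exist for antiferromagnetic systems, and some different argument might transfer strong spatial mixing for all systems. We rule out both.
\begin{quote}\itshape
The only spin systems with a Weitz-style reduction are $2$-spin systems in disguise. For general multispin systems, strong spatial mixing on trees implies neither correlation decay nor, unless $\mathsf{P}=\mathsf{NP}$, efficient approximate counting on graphs.
\end{quote}

\subsection{Background and Main Results}
\paragraph{Notation.} We write $\triangle_q$ for the simplex of distributions on $[q]$, $\delta_c$ for the point mass at $c$, and $\one$ for the all-ones vector. Products, quotients and exponentials of vectors are entrywise. For a distribution $\mu$ on configurations, $\mu_v$ is the marginal at $v$, and $\mu^\tau$ is $\mu$ conditioned on a partial assignment, or \emph{pinning}, $\tau$. An \emph{external field} $\lambda$ consists of a vector $\lambda_j\in\R^q_{\ge0}$ for each coordinate $j$, and $(\lambda\star\mu)(\tau)\propto\mu(\tau)\prod_j\lambda_j(\tau_j)$.

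An \emph{interaction matrix} is a symmetric $A\in\R_{\ge0}^{q\times q}$ whose rows $A_c$ are all nonzero. (A spin with a zero row cannot occur at the endpoint of an edge, so we discard it.) The Gibbs distribution on $G=(V,E)$ is
\[
\mu_G(\sigma)=\frac1{Z_G}\prod_{uv\in E}A_{\sigma(u),\sigma(v)}.
\]
The Potts matrix is $\one\one^\top-(1-\beta)I$. It is antiferromagnetic for $0\le\beta<1$, and $\beta=0$ gives proper colorings.

If $v$ has $d$ neighbors, with joint law $\mu$ in $G-v$, then its marginal in $G$ is $F(\mu)$, where
\begin{equation}\label{e:F}
F_c(\mu)=\frac{U_c(\mu)}{\sum_bU_b(\mu)},\qquad U_c(\mu)=\E_{\tau\sim\mu}\prod_{i=1}^dA_{c,\tau_i}.
\end{equation}
On a product measure, $U_c(\bigotimes_i\nu_i)=\prod_i\ip{A_c}{\nu_i}$, and $F$ is the belief propagation map. Rescaling a factor $\nu_i$ does not change $F$, so we allow unnormalized factors. For a tuple $\lambda=(\lambda^{(1)},\dots,\lambda^{(d)})$ of external fields on $[q]^d$, put
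\[
F^\lambda(\mu)=F\Big(\bigotimes_{i=1}^d(\lambda^{(i)}\star\mu)_i\Big).
\]
Fields may have zero entries. We only ask that $F^\lambda(\mu)$ be defined for one, and hence every, $\mu$ of full support.

A \emph{potential} is a strictly monotone $\varphi:[0,1]\to[-\infty,\infty]$ such that $t\mapsto\varphi(1/(1+e^{-t}))$ has bounded increments over intervals of length one. Every strictly monotone $\varphi:[0,1]\to\R$, continuous or not, is a potential, and so are $\log p$ and $\log\frac p{1-p}$.

\begin{definition}[after \cite{LMP24}]\label{d:reduction}
A \emph{Weitz-style reduction} for $(A,d,\varphi)$ is a distribution $\xi$ on tuples $\lambda$ such that, for every $\mu$ of full support on $[q]^d$,
\begin{equation}\label{e:reduction}
\varphi(F_c(\mu))=\E_{\lambda\sim\xi}\,\varphi(F^\lambda_c(\mu))\qquad\text{for all }c\in[q].
\end{equation}
\end{definition}

In \cite{LMP24} the identity is required for all $\mu$. Restricting to full support avoids undefined tilts, and makes a nonexistence result stronger. The main theorem of \cite{LMP24} excludes a reduction for matrices $\left[\begin{smallmatrix}\beta&\one^\top\\ \one&A'\end{smallmatrix}\right]$ in which $\beta\ge1$, all entries of $A'$ are at least $1$, and two different columns of $A'$ tie for the largest $\ell_d$ norm. Our first result decides every case.

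\begin{theorem}\label{t:main}
Let $A$ be an interaction matrix, $d\ge2$, and $\varphi$ a potential. A Weitz-style reduction for $(A,d,\varphi)$ exists if and only if $A$ has no three pairwise nonproportional rows.
\end{theorem}

In particular, for $q\ge3$ there is no reduction for proper colorings, or for the Potts model at any $\beta\ne1$. The proof does not use the strongly correlated measures of \cite{LMP24}. Arbitrarily small perturbations of product measures suffice, and for the Potts model they can be taken from a graph with a single cycle (Remark~\ref{r:hexagon}).

Theorem~\ref{t:main} concerns one method of passing from trees to graphs. Our second result concerns the conclusion that any such method would have to reach.

\begin{definition}\label{d:ssm}
A matrix $A$ with positive entries has \emph{strong spatial mixing with rate $\rho\in(0,1)$} on a class of finite graphs if there is a constant $C$ such that
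\[
\|\mu^\tau_{G,v}-\mu^{\tau'}_{G,v}\|_\TV\le C\rho^r
\]
for every $G$ in the class, every vertex $v$, and all pinnings $\tau,\tau'$ of a common set $\Lambda\not\ni v$ which agree at distance less than $r$ from $v$.
\end{definition}

\begin{theorem}\label{t:ssm}
For every $\Delta\ge3$ and $\rho\in(0,1)$, there is an interaction matrix $A$ with positive rational entries and the following properties.
\begin{enumerate}
\item[(a)] It has strong spatial mixing with rate $\rho$ on trees of maximum degree at most $\Delta$.
\item[(b)] For every $r$, there are a graph $G$ of maximum degree $3$, vertices $u,v$ at distance at least $r$, and spins $a,a'$ with $\|\mu_{G,v}^{u\gets a}-\mu_{G,v}^{u\gets a'}\|_\TV\ge\frac12$. Strong spatial mixing also fails on the class of $\Delta$-regular graphs.
\item[(c)] For some $c>0$, it is NP-hard to approximate $Z_G$ within a factor $e^{c|V|}$ on graphs of maximum degree $3$.
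\end{enumerate}
\end{theorem}

Thus the answer to Question~\ref{q:sly} is negative for every $\Delta\ge3$, even if one assumes an arbitrarily fast rate on all trees, regular or not. The number of spins is a very large constant, and the theorem makes no claim about colorings. Definition~\ref{d:ssm} is the standard notion, with pinnings; we do not assert (a) for the stronger variant in the appendix of \cite{LMP24}, which allows arbitrary external fields.

Since a contraction argument only compares distances, \cite{LMP24} also asks whether \eqref{e:reduction} can be relaxed to an inequality in some (pseudo)metric. A nondegeneracy condition is needed here, as the zero pseudometric always works. We show that no continuous metric does.

\begin{theorem}\label{t:metric}
Let $q\ge3$ and $d\ge2$. Let $A$ be a nonsingular interaction matrix for which the denominator in \eqref{e:F} never vanishes. There is no continuous metric $\cD$ on $\triangle_q$ and distribution $\xi$ such that
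\begin{equation}\label{e:metric}
\cD(F(\mu),F(\mu'))\le\E_{\lambda\sim\xi}\,\cD(F^\lambda(\mu),F^\lambda(\mu'))
\end{equation}
for all $\mu,\mu'$ of full support on $[q]^d$.
\end{theorem}

This applies to the Potts model with $0<\beta\ne1$ and to colorings with $q>d$. It covers $\cD(p,p')=\|\varphi(p)-\varphi(p')\|$ for any norm and any continuous real-valued potential. The proof is in Appendix~\ref{a:metric}.

\paragraph{On the Image of Belief Propagation}
Let $\cF_{A,d}$ be the set of values of $F$, and $\cFp_{A,d}$ the set of its values on product measures. The former is the convex hull of the points $F(\delta_\tau)$ \cite{LMP24}, so the two sets agree exactly when $\cFp_{A,d}$ is convex. The counterexamples of \cite{LMP24} rest on nonconvexity. That paper gives evidence for convexity in the antiferromagnetic Potts model, and asks whether it holds throughout the uniqueness regime, and whether convexity implies the existence of universal fields.

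\begin{theorem}\label{t:convex}
Let $q\ge3$, $d\ge2$, and $A=\one\one^\top-(1-\beta)I$ with $0\le\beta<1$. Then $\cFp_{A,d}$ is convex if and only if either $q=3$, or $\beta=0$ and $q\le d+1$.
\end{theorem}

So both answers are negative. For $q\ge4$, convexity fails at every $\beta\in(0,1)$. For $q=3$, it holds for every $d$, and yet Theorem~\ref{t:main} excludes universal fields.

\subsection{Prior Works}
The closest works are \cite{LMP24}, whose framework we use, and \cite{Sly08}. Sly constructed a multispin system with uniqueness on the regular tree and nonuniqueness on another regular graph of the same degree. This separates trees from graphs for \emph{weak} spatial mixing, and he left the strong version open. The additional difficulty is that pinnings on a tree can imitate much of what cycles do. Theorem~\ref{t:ssm} has the stronger property on trees, while on graphs even the weaker one fails. Li, Lu and Yin \cite{LLY13} showed that strong spatial mixing on regular trees need not be monotone in the degree, already for two spins. That effect plays no role here, since part (a) covers all smaller degrees and part (b) covers regular graphs.

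For antiferromagnetic systems, hardness results such as \cite{Sly10,GSV15} start from nonuniqueness on the tree and use locally tree-like gadgets. Our last step, a reduction from \textsc{Max-Cut}, is of the same standard kind, but the gadget is a cycle of bounded length. In the positive direction, tree estimates have been converted to rapid mixing on graphs of large girth \cite{CLMM23}. Chen and Liu \cite{CL26} recently proved rapid mixing for colorings with $q\ge(1+\delta)\Delta$ on graphs of girth at least five and large degree.

\paragraph{On Previous Computation Trees for Multispin Systems}
Gamarnik and Katz \cite{GK12} and Nair and Tetali \cite{NT07} built exact recursions for any number of spins. The latter deduce strong spatial mixing on graphs from a stronger hypothesis on trees, which they call very strong spatial mixing. Li and Yang \cite{LY26} combine a recursion for ratios of marginals with Birkhoff contraction in the Hilbert metric. In these recursions the subproblems depend on the spin, or pair of spins, being computed. They are therefore outside the scope of Definition~\ref{d:reduction}, where one distribution $\xi$ must serve all spins.

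\section{Proof of Theorem~\ref{t:main}}\label{s:main}
The ``if'' direction is Weitz's telescoping argument, recalled in Appendix~\ref{a:weitz}. Throughout this section, $d\ge2$ and $A$ has three pairwise nonproportional rows.

Our strategy has two steps. We first show that a reduction must leave product measures alone. We then introduce a weak correlation between two neighbors. The true marginal responds quadratically in a certain statistic of the spin, the reduction responds linearly, and a quadratic cannot agree with a linear function at three points.

Write $w_i=\lambda^{(i)}_i$ for the field that the $i$th subproblem places on the $i$th neighbor. If $\nu=\bigotimes_i\nu_i$, then $F^\lambda(\nu)=F(w\nu)$, where $w\nu=\bigotimes_iw_i\nu_i$. Call $\lambda$ \emph{neutral} if each $w_i$ is positive and constant on the support of each row of $A$, and $F(w\nu)=F(\nu)$ for all product measures $\nu$ of full support.

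We use the Choquet--Deny theorem \cite{CD60}: if $Y$ is a random vector in $\R^n$ and $g$ is a bounded Borel function with $g(x)=\E g(x+Y)$ for all $x$, then every $y$ in the support of $Y$ satisfies $g(x+y)=g(x)$ for almost every $x$. (The Borel case follows from the continuous case by mollifying $g$.)

\begin{lemma}\label{l:neutral}
If $\xi$ is a Weitz-style reduction, then $\lambda\sim\xi$ is almost surely neutral.
\end{lemma}
\begin{proof}
We may assume that $\varphi$ is increasing. For $x\in\R^{d\times q}$, regard $e^x$ as an unnormalized product measure and put $h_c(x)=\varphi(F_c(e^x))$. By \eqref{e:reduction},
\begin{equation}\label{e:harmonic}
h_c(x)=\E\,\varphi(F_c(we^x)).
\end{equation}
Replacing $x$ by $x+z$ changes $\log\frac{F_c}{1-F_c}$ by at most $2d\|z\|_\infty$. Since $\varphi$ is a potential, $h_c(\cdot+z)-h_c$ is bounded for each $z$.

\emph{Step 1: $w$ is positive.} Fix $i\in[d]$ and $a\in[q]$, and let $z$ be the unit vector in coordinate $(i,a)$. Choose $b$ with $A_{b,a}>0$, and a row $A_{b'}$ not proportional to $A_b$. The derivative of $\ip{A_{b'}}{\nu_i}/\ip{A_b}{\nu_i}$ in $\nu_i(a)$ has numerator $\ip{A_{b',a}A_b-A_{b,a}A_{b'}}{\nu_i}$. This is a nonzero linear form which does not involve $\nu_i(a)$. Hence $F(e^{x+z})\ne F(e^x)$ for almost every $x$, and for some $c$,
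\[
M:=\operatorname*{ess\,sup}_x|h_c(x+z)-h_c(x)|\in(0,\infty).
\]
Whether $F_c(we^x)$ equals $0$, or equals $1$, does not depend on $x$. So by \eqref{e:harmonic}, almost surely $\varphi(F_c(we^x))$ is finite for all $x$. For each such $w$, we claim that
\begin{equation}\label{e:boundary}
|\varphi(F_c(we^{x+z}))-\varphi(F_c(we^x))|\le M\cdot1[w_i(a)>0]\quad\text{for almost every }x.
\end{equation}
The left side vanishes if $w_i(a)=0$ or if $F_c(we^x)$ is constant in $x$. Otherwise $F_c(we^x)$ is a nonconstant analytic function with values in $(0,1)$, and its level sets are null. As $\varphi$ has countably many discontinuities, for almost every $x$ both arguments of $\varphi$ in \eqref{e:boundary} are continuity points. The left side is then the limit of $|h_c(x'+z)-h_c(x')|$ as $e^{x'}\to we^x$. We may take $x'$ outside any given null set, so the limit is at most $M$.

By \eqref{e:harmonic}, \eqref{e:boundary} and Fubini's theorem, $M\le M\Pr[w_i(a)>0]$. Thus $w_i(a)>0$ almost surely.

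\emph{Step 2: $w$ preserves $F$.} Let $Y=\log w$, and fix $y$ in its support. For every $z$, apply the Choquet--Deny theorem to $h_c(\cdot+z)-h_c$. It shows that $h_c(\cdot+y)-h_c$ agrees almost everywhere with each of its translates, so this function is almost everywhere a constant $k_c$. For almost every $x$, therefore,
\[
h_c(x+ny)=h_c(x)+nk_c\qquad\text{for all }n\in\Z,\ c\in[q].
\]
Suppose the $k_c$ are not all zero. Since $\sum_cF_c=1$, some $k_c$ is positive. As $\varphi$ is finite on $(0,1)$, we get $F_c(e^{x+ny})\to1$ when $n\to\infty$. Every other coordinate $F_b$ tends to $0$, which forces $k_b<0$. But then $F_b(e^{x+ny})\to1$ as $n\to-\infty$ for each of the $q-1\ge2$ spins $b\ne c$, which is impossible. So all $k_c$ vanish. By injectivity of $\varphi$ and continuity of $F$, we have $F(e^{x+y})=F(e^x)$ for all $x$.

\emph{Step 3: $w_i$ is constant on supports.} Given $c$, choose $A_b$ not proportional to $A_c$. Step 2 gives the polynomial identity
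\[
\prod_i\ip{A_cw_i}{\nu_i}\ip{A_b}{\nu_i}=\prod_i\ip{A_bw_i}{\nu_i}\ip{A_c}{\nu_i}.
\]
By unique factorization, $A_c$ is proportional to $A_cw_i$ or to $A_b$, and hence to $A_cw_i$.
\end{proof}

For $\pi\in\triangle_q$ of full support, $f\in\R^q$, and small $|\eps|$, define
\[
\mu_{\pi,\eps}(\tau)\propto\big(1+\eps f(\tau_1)f(\tau_2)\big)\prod_{i=1}^d\pi(\tau_i),\qquad
p(\pi)=F(\pi^{\otimes d}),\qquad
t_c=\frac{\ip{A_c\pi}{f}}{\ip{A_c}{\pi}}.
\]
At least three of the distributions $A_c\pi/\ip{A_c}\pi$ are distinct. So for any given $\pi$, a generic $f$ makes $t_c$ take at least three values.

\begin{lemma}\label{l:mismatch}
Suppose $\lambda\sim\xi$ is almost surely neutral, and put
\[
\cV(\pi)=\partial_\eps F(\mu_{\pi,\eps})\big|_{\eps=0}-\E\,\partial_\eps F^\lambda(\mu_{\pi,\eps})\big|_{\eps=0}.
\]
If $t_c$ takes at least three values, then $\cV(\pi)\ne0$. Moreover, near $\eps=0$, each derivative of $F^\lambda(\mu_{\pi,\eps})$ in $(\pi,\eps)$ is locally bounded, uniformly over neutral $\lambda$.
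\end{lemma}
\begin{proof}
Let $X_1$ and $X_2$ be the means of $f$ under the distributions proportional to $\lambda^{(1)}_2\pi$ and $\lambda^{(2)}_1\pi$. The marginal $(\lambda^{(i)}\star\mu_{\pi,\eps})_i$ is proportional to $w_i\pi(\one+\eps X_if)$ for $i=1,2$, and to $w_i\pi$ for $i\ge3$. By \eqref{e:F} and neutrality,
\[
F_c(\mu_{\pi,\eps})\propto p_c\,(1+\eps t_c^2),\qquad
F^\lambda_c(\mu_{\pi,\eps})\propto p_c\,(1+\eps t_cX_1)(1+\eps t_cX_2).
\]
Normalizing and differentiating gives
\[
\cV_c=p_c\Big(v_c-\sum_bp_bv_b\Big),\qquad v_c=t_c^2-t_c\,\E[X_1+X_2].
\]
A monic quadratic takes each value at most twice, so $v$ is not constant. All $p_c$ are positive, so $\cV\ne0$. For the last assertion, scale $\lambda^{(1)}_2$ and $\lambda^{(2)}_1$ to lie in the compact set $\triangle_q$, and note that $X_1,X_2$ are jointly smooth in these vectors and $\pi$.
\end{proof}

If $\varphi$ were smooth with nonzero derivative, we could now differentiate \eqref{e:reduction} and finish. For general $\varphi$ we differentiate in the sense of distributions.

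\begin{lemma}\label{l:transport}
Let $\Omega\subseteq\R^n$ be open and $g:\Omega\to\R$ locally bounded and Borel. Let $\Psi(x,\eps)$ and $\Psi_\lambda(x,\eps)$ be smooth maps into $\R^n$, equal to $x$ at $\eps=0$, whose derivatives of each order are locally bounded uniformly in $\lambda$. Suppose that
\[
g(\Psi(x,\eps))\le\E\,g(\Psi_\lambda(x,\eps))
\]
for $x$ in any compact subset of $\Omega$ and all sufficiently small $|\eps|$. Then $\cV\cdot\nabla g=0$ as a distribution, where $\cV=(\partial_\eps\Psi-\E\,\partial_\eps\Psi_\lambda)|_{\eps=0}$.
\end{lemma}
\begin{proof}
Let $\psi\ge0$ be smooth and supported in a small closed ball in $\Omega$. For small $|\eps|$, uniformly in $\lambda$, the map $\Psi_\lambda(\cdot,\eps)$ is a diffeomorphism near that ball. Changing variables,
\[
\int\psi(x)\,g(\Psi_\lambda(x,\eps))\,dx=\int\psi g-\eps\int g\,\dv\big(\psi\,\partial_\eps\Psi_\lambda|_{\eps=0}\big)+O(\eps^2),
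\]
with a uniform error, and likewise for $\Psi$. Letting $\eps\to0$ from both sides yields $\int g\,\dv(\psi\cV)=0$. Such $\psi$ span all test functions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}, ``only if'']
Suppose $\xi$ is a reduction. By Lemma~\ref{l:neutral}, $\lambda$ is almost surely neutral. For each $c$,
\[
\frac1{p_c(\pi)}=\sum_b\bigg(\frac{\ip{A_b}\pi}{\ip{A_c}\pi}\bigg)^d .
\]
On the set of positive vectors with $\ip{A_c}\pi=1$, all terms are convex. A term with $A_b$ not proportional to $A_c$ is strictly convex along some line. Thus $p_c$ is a nonconstant rational function, and we may choose $\pi$ in the interior of $\triangle_q$ at which every $p_c$ has nonzero differential.

Choose $f$ so that $t_c$ takes three values. By Lemma~\ref{l:mismatch}, $\cV_c(\pi)\ne0$ for some $c$. Take a short smooth curve $x\mapsto\pi_x$ through $\pi$, defined on an interval $\Omega\subset(0,1)$, with $p_c(\pi_x)=x$ and $\cV_c(\pi_x)\ne0$. Apply Lemma~\ref{l:transport} with
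\[
g=\varphi,\qquad\Psi(x,\eps)=F_c(\mu_{\pi_x,\eps}),\qquad\Psi_\lambda(x,\eps)=F^\lambda_c(\mu_{\pi_x,\eps}).
\]
The distributional derivative of $\varphi$ vanishes on $\Omega$. So $\varphi$ is almost everywhere constant there, contradicting strict monotonicity.
\end{proof}

\begin{remark}\label{r:hexagon}
For the Potts model with $\beta\ne1$, including colorings, the proof needs only Gibbs measures with external fields. Join two neighbors of $v$ by a path of length four, and put the field $\delta_1+\eps\delta_2$ on its midpoint. Put the field $\pi/(A^2)_1$ on these two neighbors and $\pi$ on the others. In $G-v$, the neighbors have law $\mu_{\pi,\eps}$ with $f=(A^2)_2/(A^2)_1$. This $f$ takes three values, and so does $t_c$ for $\pi$ near uniform. Since \eqref{e:reduction} is an equality, positive $\eps$ suffice in Lemma~\ref{l:transport}.
\end{remark}

\section{Proof of Theorem~\ref{t:ssm}}\label{s:ssm}
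We start from a very weak Ising interaction, and add a ferromagnetic Potts interaction with many states along certain edges, called \emph{links}. The Potts interaction is tuned so that a cycle of $\ell$ links locks into a common state, which remains free to vary. Such a cycle acts as one Ising vertex of high degree. In a tree, a path of links locks only when both of its ends are pinned. Its state is then determined by nearby pins, and it transmits nothing. For this to work the links must not branch, and we enforce that with an auxiliary component of the spin.

\subsection{The Interaction Matrix}
We need two known facts. First, for some $\gamma>0$, it is NP-hard to approximate the maximum cut of an $n$-vertex cubic graph within additive error $\gamma n$ \cite{BK99}. Second, for some $\eta>0$, there are arbitrarily large bipartite cubic graphs in which every set $X$ of at most half the vertices has at least $\eta|X|$ outgoing edges (see, e.g., \cite{MSS15}).

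Choose a rational $\theta$, and then an integer $m$, such that
\begin{equation}\label{e:parameters}
0<\theta-1\le\frac{\rho}{2\Delta^2},\qquad m\log\theta\ge\frac3\gamma,\qquad\theta^{m\eta/8}\ge8.
\end{equation}
Put $\ell=6m$ and $K=5\Delta$. We will take an integer $T$ large, and after that an integer $L$ large. Set
\[
N=T^{2\ell+1},\qquad B=T^{2\ell-1}.
\]

Each spin has a \emph{kind} $\kappa$ and a \emph{label} $y=(s,x)\in\{\pm1\}\times[N]$, whose first component is its \emph{sign}. There are four kinds: void ($\kO$), connector ($\kC$), disabled ($\kD$), and site ($\kS$). For each pair $(\kappa,y)$ there are $L^{K^2+e(\kappa)}$ identical spins, where
\[
e(\kO)=-K^2,\qquad e(\kC)=5K,\qquad e(\kD)=-5,\qquad e(\kS)=0.
\]
These multiplicities take the place of an external field. On ordered pairs of kinds, let $e(\kC,\kappa')=-2K$ for $\kappa'\ne\kO$, let $e(\kD,\kC)=2$, and let $e(\kappa,\kappa')=0$ otherwise. The entry of $A$ between spins with data $(\kappa,y)$ and $(\kappa',y')$ is
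\begin{equation}\label{e:matrix}
L^{e(\kappa,\kappa')+e(\kappa',\kappa)}\cdot
\begin{cases}
\theta^{1[s\ne s']}&\text{if }\kappa=\kappa'=\kS,\\
1+B\cdot1[y=y']&\text{if }\{\kappa,\kappa'\}=\{\kS,\kC\},\\
1&\text{otherwise.}
\end{cases}
\end{equation}
A \emph{link} is an edge between a site and a connector. Note that a void spin has interaction $1$ with every spin.

Fix a graph of maximum degree at most $\Delta$ and a pinning, possibly empty. Call the unpinned vertices \emph{free}. Given all kinds and labels, the choices among identical spins are uniform and independent, so we sum them out. Up to a constant, which is $L^{K^2|V|}$ when there are no pins, an assignment $(\kappa,y)$ of kinds and labels has weight $L^{\cE(\kappa)}W_\kappa(y)$. Here $W_\kappa(y)$ is the product over edges of the second factor in \eqref{e:matrix}, and
\begin{equation}\label{e:energy}
\cE(\kappa)=-K^2\,|\{v:\kappa_v=\kO\}|+K\sum_{v:\kappa_v=\kC}(5-2n_v)+\sum_{v:\kappa_v=\kD}(2n'_v-5),
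\end{equation}
where $n_v$ and $n'_v$ count the nonvoid neighbors and the connector neighbors of $v$.

Extend the pinned kinds to an assignment $\kappa^*$ by the following rules, applied in order.
\begin{enumerate}
\item No free vertex is void.
\item A free vertex is a connector if it has at most two nonvoid neighbors.
\item Any other free vertex is disabled if it has at least three connector neighbors, and is a site otherwise.
\end{enumerate}
Under $\kappa^*$, \emph{every free vertex meets at most two links}. Also, for a given graph, $\kappa^*_v$ depends only on the pinning within distance two of $v$.

\begin{lemma}\label{l:kinds}
For every labeling $y$, summing over all $\kappa$ consistent with the pinning,
\[
1\le\frac{\sum_\kappa L^{\cE(\kappa)}W_\kappa(y)}{L^{\cE(\kappa^*)}W_{\kappa^*}(y)}\le\Big(1+\frac{3(1+B)^\Delta}L\Big)^{|V|}.
\]
\end{lemma}
\begin{proof}
Changing the kind of one vertex changes each of the two sums in \eqref{e:energy} by at most $4\Delta$. We transform $\kappa$ into $\kappa^*$ one free vertex at a time, in three rounds.

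First turn each free void vertex into a site. Each change raises $\cE$ by at least $K^2-4\Delta K-4\Delta\ge1$. The numbers $n_v$ are now final. Next, make the set of connectors correct, turning unwanted connectors into sites. Since $5-2n_v$ is odd, each change raises the first sum by at least $1$, and so raises $\cE$ by at least $K-4\Delta\ge1$. The numbers $n_v'$ are now final. Lastly, exchange $\kS$ and $\kD$ where needed. Each change raises the second sum by at least $1$ and affects nothing else.

Hence $\cE(\kappa)\le\cE(\kappa^*)-j$ if $\kappa$ differs from $\kappa^*$ at $j$ vertices. Every edge factor of $W$ lies in $[1,1+B]$, so $W_\kappa(y)\le(1+B)^{\Delta j}W_{\kappa^*}(y)$. There are at most $\binom{|V|}j3^j$ such $\kappa$, and we sum over $j$.
\end{proof}

\subsection{Strong Spatial Mixing on Trees}
Let $\alpha(r)$ be the supremum of $\|\mu_v^\tau-\mu_v^{\tau'}\|_\TV$ over finite trees of maximum degree at most $\Delta$, vertices $v$, and pinnings as in Definition~\ref{d:ssm}. It is nonincreasing in $r$. The following standard finite-size criterion, in the spirit of Dobrushin and Shlosman \cite{DS85}, lets us work at a single scale.

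\begin{lemma}\label{l:finite}
If $\alpha(R)\le(\rho/\Delta)^R$ for some $R\ge1$, then $\alpha(r)\le\rho^{r-R}$ for all $r$.
\end{lemma}
\begin{proof}
Let $\tau,\tau'$ agree at distance less than $R+r$ from $v$, with $r\ge1$. Let $X$ be the set of free vertices at distance $R$ from $v$. Couple the spins on $X$ one at a time, optimally given the earlier ones. As long as they have agreed, the next pair disagrees with probability at most $\alpha(r)$. If all of them agree, the conditional marginals at $v$ coincide. Otherwise these marginals are within $\alpha(R)$ of each other. Thus $\alpha(R+r)\le\Delta^R\alpha(r)\alpha(R)\le\rho^R\alpha(r)$, and we iterate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ssm}(a)]
Choose $R$ so that $r=R-\ell-2$ is positive and
\begin{equation}\label{e:R}
\Big(\frac\rho{2\Delta}\Big)^{r}\le\frac12\Big(\frac\rho\Delta\Big)^R.
\end{equation}
This choice does not depend on $T$ or $L$. By conditioning on the vertices at distance $R$ from $v$, it suffices in bounding $\alpha(R)$ to consider trees of depth at most $R$ rooted at $v$. These have at most $n_0=\Delta^{R+1}$ vertices. By Lemma~\ref{l:kinds}, for fixed $T$ the kinds equal $\kappa^*$ with probability tending to $1$ as $L\to\infty$, uniformly over these trees and their pinnings. So we study the law of the labels given $\kappa^*$, which is proportional to $W_{\kappa^*}$.

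\emph{The limit $T\to\infty$.} The links between free vertices divide the free vertices into paths, possibly with a single vertex. Each such path $P$ has at most two links to pinned vertices. Call $P$ \emph{frozen} if it has two, the two pinned vertices have the same label, and $|P|\le\ell-1$. Let $\omega_P$ be the product of $1+B\cdot1[y_u=y_{u'}]$ over all links $uu'$ meeting $P$.

Expand $\omega_P$ as a sum over sets $J$ of links, and average over uniform labels on $P$. The empty set contributes $1$. A nonempty $J$ which does not join two pinned vertices contributes $(B/2N)^{|J|}\le T^{-2}$. The only remaining possibility is that $J$ is the whole path between two pinned vertices. Its contribution is zero if their labels differ, and otherwise is
\[
B^{|P|+1}(2N)^{-|P|}=2^{-|P|}\,T^{2(\ell-|P|)-1}.
\]
This tends to infinity if $|P|\le\ell-1$, and to zero if $|P|\ge\ell$. So the distribution proportional to $\omega_P$ is within $o(1)$ in total variation of a point mass if $P$ is frozen, and of the uniform distribution otherwise. In the first case, every vertex of $P$ takes the label of the two pins.

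Up to a constant, $W_{\kappa^*}$ is $\prod_P\omega_P$ times the Ising factors on site--site edges, whose product lies in $[1,\theta^{n_0}]$. Hence, uniformly over our trees and pinnings, the law of the labels is within $o(1)$ of the following \emph{ideal law}. Frozen paths take the labels of their pins. At the other free vertices, the components $x$ are uniform and independent of everything else. Their signs follow the Ising model with weight $\theta^{1[s\ne s']}$ on site--site edges, conditioned on the pinned and frozen signs.

\emph{Decay in the ideal law.} The kind of a vertex, whether it is frozen, and its label if frozen depend only on the pinning within distance $\ell+1$ of it. If $\tau,\tau'$ agree at distance less than $R$ from $v$, then these data agree throughout the ball of radius $r$ about $v$. It remains to bound the influence of the signs at distance $r$ on the sign of $v$, in an Ising model on a forest with some fixed signs.

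A child with log-odds $h$ adds $\log\frac{e^h+\theta}{\theta e^h+1}$ to the log-odds of its parent. This function is $(\theta-1)$-Lipschitz, and its range has length $2\log\theta\le2(\theta-1)$. So the log-odds at $v$ vary by at most $2(\Delta(\theta-1))^r$. By \eqref{e:parameters}, the two ideal marginals are within $(\rho/2\Delta)^r$ in total variation.

By \eqref{e:R}, taking $T$ and then $L$ large gives $\alpha(R)\le(\rho/\Delta)^R$. Now apply Lemma~\ref{l:finite}.
\end{proof}

\subsection{Long-Range Order and Hardness on Graphs}
Let $H$ be a cubic graph on $[n]$. Replace each vertex $i$ by a cycle of length $\ell=6m$, and call every second vertex of the cycle a \emph{port}. For each edge $ij$ of $H$, join $m$ ports of cycle $i$ to $m$ ports of cycle $j$ by a matching, using every port exactly once. The resulting graph $G$ has $\ell n$ vertices and maximum degree $3$. With no pinning, $\kappa^*$ makes the ports sites and all other vertices connectors. The links are exactly the cycle edges.

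Choose a port $u_i$ on each cycle. For $s\in\{\pm1\}^n$, let $Z_G(s)$ be the total weight of configurations in which each $u_i$ has sign $s_i$. Let $\cut(s)$ be the number of edges $ij$ of $H$ with $s_i\ne s_j$.

\begin{lemma}\label{l:gadget}
Let $\Gamma=L^{K^2\ell+3mK}N^\ell T$. If $T$ and then $L$ are large enough, then for all $H$ and $s$,
\[
\Gamma^n\,\theta^{m\cut(s)}\le Z_G(s)\le(2\Gamma)^n\,\theta^{m\cut(s)}.
\]
\end{lemma}
\begin{proof}
First restrict to the kinds $\kappa^*$, for which $\cE(\kappa^*)=3mKn$. Fix the signs on one cycle, expand the product of its link factors over sets $J$ of links, and sum over the components $x$. A proper subset $J$ contributes $B^{|J|}N^{\ell-|J|}=N^\ell T^{-2|J|}$ if the signs agree along $J$, and zero otherwise. The full cycle contributes $B^\ell N=N^\ell T$ if all signs agree. So the total is
\[
N^\ell\big(T\cdot1[\text{all signs on the cycle agree}]+\zeta\big),\qquad1\le\zeta\le(1+T^{-2})^\ell\le2,
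\]
where $\zeta$ depends on the signs. Keeping only sign assignments which are constant on every cycle gives the lower bound.

In general, the number of port--port edges with unequal signs is at most $m\cut(s)$ plus $3m$ for each nonconstant cycle. Each cycle has $2^{\ell-1}$ sign patterns consistent with $s$. Using Lemma~\ref{l:kinds} to restore the other kinds, we get
\[
Z_G(s)\le\Gamma^n\theta^{m\cut(s)}\Big(1+\frac{2^\ell\theta^{3m}}T\Big)^n\Big(1+\frac{3(1+B)^\Delta}L\Big)^{\ell n}.
\]
For $T$ and then $L$ large, the product of the last two factors is at most $2^n$.
\end{proof}

Fix $T$ and $L$ large enough for both part (a) and Lemma~\ref{l:gadget}. This fixes $A$.

\begin{proof}[Proof of Theorem~\ref{t:ssm}(b)]
Let $H$ be a bipartite cubic graph with expansion $\eta$ and bipartition $\chi\in\{\pm1\}^n$. The edges not cut by $s$ are exactly those leaving $\{i:s_i=\chi_i\}$. If $|\sum_i\chi_is_i|<3n/4$, then this set and its complement both have at least $n/8$ elements, so $\cut(s)\le\cut(\chi)-\eta n/8$. By Lemma~\ref{l:gadget} and \eqref{e:parameters}, all such $s$ together have probability at most $(4\theta^{-m\eta/8})^n\le2^{-n}$. Therefore
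\[
\sum_{i,j}\chi_i\chi_j\,\E[s_is_j]\ge(1-2^{-n})\tfrac9{16}n^2.
\]
Only $O_r(n)$ pairs $u_i,u_j$ are at distance less than $r$. So for large $n$, some pair at distance at least $r$ has $|\E[s_is_j]|\ge\frac12$. The matrix $A$ is invariant under reversing all signs, so $\E[s_j\mid s_i=\pm1]=\pm\E[s_is_j]$. The laws of the spin at $u_j$ given $s_i=1$ and given $s_i=-1$ are thus at distance at least $\frac12$. Each is a mixture of the laws $\mu_{G,u_j}^{u_i\gets a}$, and convexity yields the required spins $a,a'$.

To obtain a $\Delta$-regular example, take two copies of $G$, join each vertex of degree less than $\Delta$ to its twin, and repeat until the graph is regular. The original $G$ remains an induced subgraph with unchanged distances. Pinning all other vertices to a void spin gives back $\mu_G$, and with it the same violation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ssm}(c)]
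Summing Lemma~\ref{l:gadget} over $s$ gives
\[
0\le\log Z_G-n\log\Gamma-m\log\theta\cdot\max_s\cut(s)\le n\log4.
\]
An approximation of $Z_G$ within a factor $e^n=e^{|V|/\ell}$ therefore determines the maximum cut of $H$ within additive error $3n/(m\log\theta)\le\gamma n$.
\end{proof}

\section{Convexity of $\cFp_{A,d}$ for Antiferromagnetic Potts}\label{s:convex}
We prove Theorem~\ref{t:convex} by finding faces of the polytope $\cF_{A,d}$ and checking whether product measures fill them. For $\tau\in[q]^d$, let $n_c$ be the number of coordinates equal to $c$. Then $U_c(\delta_\tau)=\beta^{n_c}$, with $0^0=1$.

\begin{lemma}\label{l:face}
Let $1\le k\le\min\{d,q-2\}$, and let $m\in\Z_{\ge0}^{q-1}$ have sum $d-k$. If $\beta=0$, assume $k=d$. Call $\tau$ \emph{tight} if $n_q=0$ and $n_c-m_c\in\{0,1\}$ for all $c<q$. Then every $\mu$ satisfies
\[
\sum_{c<q}\beta^{-m_c}F_c(\mu)\ge\big(q-1-(1-\beta)k\big)F_q(\mu),
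\]
with equality if and only if $\mu$ is supported on tight configurations.
\end{lemma}
\begin{proof}
For integers $j$, nonnegative if $\beta=0$, we have $\beta^j\ge1-(1-\beta)j$, with equality exactly for $j\in\{0,1\}$. Hence
\[
\sum_{c<q}\beta^{n_c-m_c}\ge q-1-(1-\beta)(k-n_q)\ge\big(q-1-(1-\beta)k\big)\beta^{n_q},
\]
with equality throughout exactly when $\tau$ is tight. Average over $\tau\sim\mu$ and normalize.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:convex}]
\emph{The nonconvex cases.} If $\beta>0$ and $q\ge4$, let $k=2$. If $\beta=0$ and $q\ge d+2$, let $k=d$. Put $m=(d-k,0,\dots,0)$. Let $\mu$ be a distribution on tight configurations under which $\{c:n_c=m_c+1\}$ is a uniform $k$-subset of $[k+1]$.

Suppose $F(\nu)=F(\mu)$ for a product measure $\nu$. By Lemma~\ref{l:face}, $\nu$ is also supported on tight configurations. For any such measure, $U_q=1$ and $U_c=\beta^{m_c}(1-(1-\beta)\E[n_c-m_c])$ for $c<q$. So $F$ determines the means $\E n_c$. Under $\nu$, the fractional part of $\E n_c$ is therefore $\frac k{k+1}$ for $c\le k+1$, and zero for all other $c$.

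Under $\nu$, each $n_c$ is a sum of independent indicators and takes at most two values. So at most one of $\nu_1(c),\dots,\nu_d(c)$ lies in $(0,1)$, and that one equals the fractional part of $\E n_c$. Consequently some $\nu_i$ has an entry $\frac k{k+1}$, and all of its entries lie in $\{0,\frac k{k+1},1\}$. Since $\frac12<\frac k{k+1}<1$, they cannot sum to $1$.

\emph{The case $\beta=0$, $q\le d+1$.} Let $p\in\triangle_q$, and relabel the colors so that $p_q$ is largest. By the intermediate value theorem, some $t\in(0,1/p_q]$ satisfies $\prod_{i<q}(1-tp_i)=tp_q$. Let $\nu_i=(1-tp_i)\delta_i+tp_i\delta_q$ for $i<q$, and let any remaining factors be uniform. Then $U(\nu)$ is a positive multiple of $p$. Thus $\cFp_{A,d}=\triangle_q$. This includes $q=3$, $\beta=0$.

\emph{The case $q=3$, $\beta>0$.} Distinct count vectors $(n_1,n_2,n_3)$ give distinct points $F(\delta_\tau)$. The $3d$ count vectors with a zero coordinate form a cycle, in which consecutive vectors differ by recoloring one coordinate of $\tau$. By Lemma~\ref{l:face} with $k=1$ and the colors permuted, the images of consecutive vectors span an edge of the polygon $\cF_{A,d}$. These edges form a closed cycle, so they are its whole boundary.

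Now start at $(\delta_1,\dots,\delta_1)\in\triangle_3^d$. Move the factors linearly to $\delta_2$, one at a time, then to $\delta_3$, and then back to $\delta_1$. The image of this loop under $F$ runs once around the boundary. The loop is contractible in $\triangle_3^d$, so $F$ cannot omit an interior point of the polygon.
\end{proof}

\section{Future Directions}
Theorem~\ref{t:ssm} shows that a transfer of strong spatial mixing from trees to graphs must use some property of the interaction. Our construction depends on a strong ferromagnetic interaction along links, so the most important case remains open.

\begin{question}
Suppose $A$ has exactly one positive eigenvalue. Does strong spatial mixing on all trees of maximum degree $\Delta$ imply strong spatial mixing on all graphs of maximum degree $\Delta$?
\end{question}

By Theorems~\ref{t:main} and~\ref{t:metric}, a proof for colorings could not go through \eqref{e:reduction} or \eqref{e:metric}. We have also made no attempt to economize on spins.

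\begin{question}
Is there a system with three spins that has strong spatial mixing on all trees, but not on all graphs, of some maximum degree $\Delta$?
\end{question}

\appendix
\section{Weitz's Reduction for Two Classes of Rows}\label{a:weitz}
The following argument is that of \cite{Wei06}, in the formulation of \cite{LMP24}.

\begin{proof}[Proof of Theorem~\ref{t:main}, ``if'']
Suppose every row of $A$ is a positive multiple of $u$ or of $u'$, where $u,u'$ are rows of $A$, possibly equal. Let $\lambda^{(i)}_j$ be $u$ for $j<i$, $\one$ for $j=i$, and $u'$ for $j>i$. For $\mu$ of full support, put $\nu_i=(\lambda^{(i)}\star\mu)_i$ and
\[
Z_i=\E_{\tau\sim\mu}\prod_{j\le i}u(\tau_j)\prod_{j>i}u'(\tau_j)>0 .
\]
Then $\ip u{\nu_i}/\ip{u'}{\nu_i}=Z_i/Z_{i-1}$, and the product of these ratios is $Z_d/Z_0$. We also have $U_c(\mu)=t^dZ_d$ if $A_c=tu$, and $U_c(\mu)=t^dZ_0$ if $A_c=tu'$. So $U(\mu)$ is proportional to $U(\bigotimes_i\nu_i)$. Thus $F^\lambda(\mu)=F(\mu)$, and the point mass at $\lambda$ is a reduction for every potential.
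\end{proof}

\section{The Metric Relaxation}\label{a:metric}
We use one fact about random walks. If $S_n$ is a sum of $n$ i.i.d.\ real random variables which are not almost surely zero, then $\Pr[|S_n|\le t]\to0$ for every $t$. This is trivial for constant steps, and otherwise follows from the Kolmogorov--Rogozin inequality \cite{Rog61}.

\begin{proof}[Proof of Theorem~\ref{t:metric}]
Suppose \eqref{e:metric} holds. Since $A$ is nonsingular, its $q\ge3$ rows are pairwise nonproportional. We first show that each $w_i$ is almost surely a positive multiple of $\one$, so that $\lambda$ is neutral.

Fix $i$ and $a$. For a product measure $\nu$, let $\nu'$ be obtained by doubling $\nu_i(a)$ and renormalizing, and put $g_{i,a}(\nu)=\cD(F(\nu),F(\nu'))$. This function is continuous on $\triangle_q^d$ and vanishes when $\nu_i(a)=0$. Its maximum $M$ is positive, by the computation at the start of Step 1 of Lemma~\ref{l:neutral}. For $\nu$ of full support, \eqref{e:metric} gives
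\[
g_{i,a}(\nu)\le\E\,g_{i,a}(w\nu)\le M\Pr[w_i(a)>0].
\]
Hence $w$ is almost surely positive. We may then iterate to get $g_{i,a}(\nu)\le\E\,g_{i,a}(W^{(n)}\nu)$, where $W^{(n)}$ is a product of $n$ independent copies of $w$.

Suppose $w_i(a)/w_i(b)$ is not almost surely $1$, and let $S_n=\log(W^{(n)}_i(a)/W^{(n)}_i(b))$. After exchanging $a$ and $b$ if necessary, $\limsup_n\Pr[S_n<-t]\ge\frac12$ for every $t$. On the event $S_n<-t$, the $i$th factor of $W^{(n)}\nu$, normalized, gives $a$ mass at most $e^{-t}\nu_i(a)/\nu_i(b)$. Letting $t\to\infty$ and using uniform continuity, we get $g_{i,a}(\nu)\le M/2$ for every $\nu$ of full support. This contradicts the definition of $M$.

The map $\pi\mapsto p(\pi)=F(\pi^{\otimes d})$ has the smooth inverse $\pi\propto A^{-1}p^{1/d}$. It is thus a diffeomorphism from the interior of $\triangle_q$ onto a relatively open set $\Omega\subseteq\triangle_q$, and we use $p$ as the coordinate. Fix $p^0\in\Omega$. By Lemma~\ref{l:mismatch}, we can choose $f$ so that the smooth vector field $\cV$ is nonzero at $p^0$.

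Put $g=\cD(\cdot,p^0)$. In \eqref{e:metric}, take $\mu'$ to be the i.i.d.\ measure with $F(\mu')=p^0$. By neutrality $F^\lambda(\mu')=p^0$, so
\[
g(F(\mu_{\pi,\eps}))\le\E\,g(F^\lambda(\mu_{\pi,\eps})).
\]
Lemma~\ref{l:transport} gives $\cV\cdot\nabla g=0$. Near $p^0$, choose coordinates in which $\cV$ is a coordinate vector field. Since $g$ is continuous, it is constant along the flow line through $p^0$. So $\cD(p,p^0)=0$ for some $p\ne p^0$, and $\cD$ is not a metric.
\end{proof}

\end{document}
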